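# Fano and weak Fano bundles of small rank split

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a vector bundle of rank $r$ on $\mathbb P^n$. We prove that $E$ is a direct sum of line bundles if $\mathbb P(E)$ is Fano and $r<n/2$, or if $-K_{\mathbb P(E)}$ is nef and $r<n/3$. We also prove that a Fano bundle of rank $r\le n/3$ on a smooth $n$-dimensional complete intersection splits. This extends the rank two splitting theorems of Ancona–Peternell–Wiśniewski and Yasutake to every rank, with bounds linear in the rank.

## 1. Introduction

We work over $\mathbb C$, and $\mathbb P(E)$ parametrizes one-dimensional quotients. A bundle $E$ is *Fano* if $-K_{\mathbb P(E)}$ is ample. It is *weak Fano*, or *almost Fano*, if $-K_{\mathbb P(E)}$ is nef and big. It *splits* if it is a direct sum of line bundles.

### Previous results

Ancona, Peternell and Wiśniewski [APW] proved that rank two Fano bundles split on $\mathbb P^n$ for $n\ge4$ and on the quadric $Q^n$ for $n\ge6$. Yasutake [Y] proved that rank two weak Fano bundles on $\mathbb P^n$ split for $n\ge4$, and listed the possibilities for $n\le 3$. His other main result, that the base of a weak Fano bundle is weak Fano, was extended to all smooth morphisms by Fujino and Gongyo [FG].

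The rank two theory has since been carried to other bases. Muñoz, Occhetta and Solá Conde [MOS] classified rank two Fano bundles on Fano manifolds with $H^2\cong H^4\cong\mathbb Z$. Rank two weak Fano bundles were classified on Fano threefolds of Picard rank one by Fukuoka, Hara and Ishikawa [FHI], and on $Q^n$, $n\ge4$, by Takahashi [T1, T2].

In arbitrary rank on $\mathbb P^n$ there are classifications when $c_1$ is very small. These cover nef bundles with $c_1\le3$ [PSW, O] and globally generated bundles with $c_1\le5$ [ACM]. To my knowledge, it was not known for any $r\ge3$ that Fano bundles of rank $r$ on $\mathbb P^n$ split when $n$ is large.

### New results

**Theorem 1.** *Let $E$ be a vector bundle of rank $r\ge2$ on $\mathbb P^n$ such that $-K_{\mathbb P(E)}$ is nef. Then $E$ splits in each of the following cases:*

* (a) *$n>2r$ and $-K_{\mathbb P(E)}$ is ample;*
* (b) *$n>3r$;*
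* (c) *$n>2r$ and $r$ does not divide $2(n+1-c_1(E))$;*
* (d) *$r=2$ and $n\ge4$.*

This gives a complete classification in these ranges. After a twist, a split bundle has the form
$$\mathcal O\oplus\mathcal O(a_1)\oplus\dots\oplus\mathcal O(a_{r-1}),\qquad a_i\ge0 .$$
The nef cone of its projectivization is spanned by the tautological class $\xi$ and the hyperplane class $H$, and $-K=r\xi+(n+1-\sum a_i)H$. So $-K$ is nef exactly when $\sum a_i\le n+1$, and ample exactly when $\sum a_i\le n$. If it is nef, it is also big [Y, Proposition 2.1]. In particular, (d) shows that the bigness hypothesis in Yasutake's splitting theorem is unnecessary.

**Theorem 2.** *Let $M\subset\mathbb P^N$ be a smooth Fano complete intersection of dimension $n$, with $\omega_M=\mathcal O(-\iota)$. A vector bundle $E$ of rank $r\ge2$ on $M$ splits in each of the following cases:*

* (a) *$n\ge3r$ and $-K_{\mathbb P(E)}$ is ample;*
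* (b) *$n>3r$, $-K_{\mathbb P(E)}$ is nef, and $r$ does not divide $\iota-c_1(E)$.*

Theorem 1 also gives a case of Hartshorne's complete intersection conjecture.

**Corollary 3.** *A nef bundle of rank $r$ on $\mathbb P^n$ splits if $c_1\le n$ and $r<n/2$, or if $c_1=n+1$ and $r<n/3$.*

*Consequently, let $Z\subset\mathbb P^n$ be a smooth subvariety of codimension $r$ which is the zero scheme of a section of a nef bundle of rank $r$. If $Z$ is Fano and $\dim Z>n/2$, or if $\omega_Z$ is trivial and $\dim Z>2n/3$, then $Z$ is a complete intersection.*

The bound in Theorem 2(a) is sharp for $r=2$, because the Cayley bundle on $Q^5$ is Fano [APW]. On $\mathbb P^n$, no bound better than $r\le n-2$ can hold for all $n$. Indeed, for odd $n\geq 3$ the null correlation bundle is nonsplit of rank $n-1$ and has a globally generated twist with $c_1=n-1$. I do not settle the range $n/2\le r\le n-2$ for $r\ge3$.

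### Method

Le Potier's theorem, applied to both $\Lambda^kE$ and $\Lambda^{r-k}E$, shows that a Fano bundle satisfies
$$H^j(\Lambda^kE(t))=0\quad\text{for all }t,\qquad\text{whenever } j,k\geq 1 \text{ and } r<j+k<n.$$
The case $k=1$ lets us represent $E$ by a short minimal complex of free modules. If this complex had a term in positive degree, the top cohomology of one of its exterior powers would fall into the vanishing range.

When $-K$ is only nef, one twist escapes the vanishing theorem. Sections 4 and 5 deal with that twist. On a complete intersection we must also prove that the complex is bounded, which we do in Section 6.

Le Potier's theorem was already used for this problem in [APW, Y]. The description of bundles by free complexes goes back to Horrocks [H]. The use of multilinear operations on such complexes is inspired by work of Kumar, Peterson and Rao on monads [KPR].

## 2. A gap in cohomology

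Throughout, $M\subset\mathbb P^N$ is a smooth complete intersection of dimension $n\ge4$, with $\omega_M=\mathcal O(-\iota)$ and $\iota>0$. We allow $M=\mathbb P^n$, in which case $\iota=n+1$. Write $H^j_*(G)=\bigoplus_tH^j(M,G(t))$. We have $\operatorname{Pic}M=\mathbb Z\cdot\mathcal O(1)$ and $H^j_*(\mathcal O)=0$ for $0<j<n$.

Let $E$ have rank $r\ge2$, and put
$$X=\mathbb P(E),\qquad a=\frac{\iota-c_1(E)}r\in\mathbb Q .$$
Then $-K_X=r(\xi+aH)$. Replacing $E$ by $E(1)$ lowers $a$ by $1$.

We use Le Potier's theorem in the following form [L, Theorem 7.3.5]. If $W$ is an ample bundle of rank $r$ on a smooth projective variety $Y$, then
$$H^j(Y,\omega_Y\otimes\Lambda^kW)=0\qquad\text{for }k\ge1,\ j+k>r.$$

**Lemma 4.** *Suppose that $-K_X$ is nef and $1\le k\le r-1$. Then*
$$H^j(\Lambda^kE(t))=0\quad\text{if } j>r-k\text{ and }t>ka-\iota,\tag{1}$$
$$H^j(\Lambda^kE(t))=0\quad\text{if } j<n-k\text{ and }t<ka-\iota.\tag{2}$$
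*If $-K_X$ is ample, both statements also hold for $t=ka-\iota$.*

*Proof.* Put $s=t+\iota$. If $s>ka$, then $\xi+(s/k)H$ is ample, since it lies strictly between the nef class $\xi+aH$ and an ample class $\xi+mH$ with $m\gg0$. If $-K_X$ is ample, this class is also ample for $s=ka$.

Take a Bloch–Gieseker cover [L, Theorem 4.1.10]. This is a finite surjection $f:Y\to M$ from a smooth projective variety, with a line bundle $A$ such that $f^*\mathcal O(1)=A^k$. The bundle $W=f^*E\otimes A^s$ is ample, because its tautological class is the pullback of $\xi+(s/k)H$ by a finite map. Moreover $\Lambda^kW=f^*((\Lambda^kE)(s))$. The trace map makes $\omega_M$ a direct summand of $f_*\omega_Y$, so Le Potier's theorem gives (1).

By Serre duality, $H^j(\Lambda^kE(t))$ is dual to $H^{n-j}(\Lambda^{r-k}E(t'))$, where $t'=-t-\iota-c_1(E)$. Since
$$t'-\big((r-k)a-\iota\big)=(ka-\iota)-t,$$
statement (2) follows from (1) for $r-k$. ∎

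Here and below, $\Lambda^kE(t)$ means $(\Lambda^kE)(t)$. Using $\Lambda^kE^*=\Lambda^{r-k}E(-c_1(E))$, we can rewrite the lemma for the dual bundle. For $1\le k\le r-1$,
$$H^j(\Lambda^kE^*(t))=0\quad\text{if }j>k\text{ and }t>-ka,\tag{3}$$
$$H^j(\Lambda^kE^*(t))=0\quad\text{if }j<n-r+k\text{ and }t<-ka.\tag{4}$$

**Corollary 5.** *Suppose that $-K_X$ is nef, $j,k\ge1$, and $r<j+k<n$. Then $H^j_*(\Lambda^kE)$ is concentrated in degree $ka-\iota$. It is zero if $-K_X$ is ample or if $ka\notin\mathbb Z$.*

*Proof.* For $k<r$, combine (1) and (2). For $k\ge r$, the bundle $\Lambda^kE$ is a line bundle or zero, and $0<j<n$. ∎

## 3. Free complexes

Let $R$ be the homogeneous coordinate ring of $M$, let $\mathfrak m$ be its irrelevant ideal, and let $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. The ring $R$ is Cohen–Macaulay of dimension $n+1$.

A *free complex* $C$ is a cochain complex of finitely generated graded free $R$-modules. We call $C^j$ its term in *position* $j$, and reserve *degree* for the internal grading. The complex is *minimal* if $dC\subset\mathfrak mC$. It *represents* a bundle $G$ if its sheafification has cohomology $G$ in position $0$ and is exact elsewhere.

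We will use two elementary facts about a nonzero bounded minimal complex $C$.

* **(F1)** If $C^b$ is its last nonzero term, then $H^b(C)/\mathfrak mH^b(C)=C^b/\mathfrak mC^b$. Thus $H^b(C)$ is nonzero in the degree of each basis element of $C^b$. This only requires $C$ to be bounded above.
* **(F2)** If $e$ is the least degree of a basis element of $C$, then the degree $e$ part of $C$ has zero differential. Thus $C$ has nonzero cohomology in degree $e$.

Now let $C$ be a bounded free complex in positions $\ge-\ell$. Since $R$ is Cohen–Macaulay,
$$H^j_{\mathfrak m}(C)=H^{j-n-1}\big(C\otimes H^{n+1}_{\mathfrak m}(R)\big).\tag{5}$$
This vanishes for $j\le n-\ell$. The triangle
$$R\Gamma_{\mathfrak m}(C)\longrightarrow C\longrightarrow R\Gamma(U,C)\tag{6}$$
therefore shows that $H^j(C)\to H^j(U,C)$ is injective for $j\le n-\ell$.

Define $\Lambda^kC$ as the image of the antisymmetrizer on $C^{\otimes k}$, using the Koszul sign rule. Its terms are built from exterior powers of the terms of $C$ in even positions and symmetric powers of those in odd positions. It lies in positions $\ge-k\ell$, and it is minimal if $C$ is.

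In characteristic zero, $\Lambda^k$ is a direct summand of the $k$-th tensor power functor. It therefore preserves quasi-isomorphisms between bounded complexes of vector bundles. So if $C$ represents $G$, then $\Lambda^kC$ represents $\Lambda^kG$, and we obtain graded injections
$$H^j(\Lambda^kC)\hookrightarrow H^j_*(\Lambda^kG)\qquad\text{for }j\le n-k\ell.\tag{7}$$

**Lemma 6.** *Let $G$ be a nonzero vector bundle on $M$, and let $0\le s\le n-1$. There is a minimal free complex $C=C(G,s)$ representing $G$, in positions $\le s$, such that*
$$H^j(C)=H^j_*(G)\quad(j\le s),\qquad H^j_{\mathfrak m}(C)=0\quad(j\le s+1).$$
*If $C$ is bounded, then it lies in positions $[s+1-n,\,s]$. It is always bounded if $M=\mathbb P^n$.*

*Proof.* Pull $G$ back to $U$. The complex of graded modules $R\Gamma(U,G)$ has cohomology $H^j_*(G)$. These modules are finitely generated for $j<n$ and are $\mathfrak m$-torsion for $j>0$.

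Let $C$ be a minimal free resolution of the truncation $\tau^{\le s}R\Gamma(U,G)$. It represents $G$. By (6),
$$R\Gamma_{\mathfrak m}(C)\simeq\big(\tau^{>s}R\Gamma(U,G)\big)[-1],$$
which gives the stated vanishing.

Suppose $C$ is bounded, with first nonzero term $C^{-\ell}$. By minimality, the differential kills the nonzero socle of $C^{-\ell}\otimes H^{n+1}_{\mathfrak m}(R)$. So $H^{n+1-\ell}_{\mathfrak m}(C)\ne0$ by (5), and hence $n+1-\ell\ge s+2$.

The last assertion is Hilbert's syzygy theorem. ∎

We will apply this under the condition
$$H^j_*(E)=0\qquad\text{for }r\le j\le n-2.\tag{G}$$
If (G) holds, then by (F1) the complex $C(E,n-2)$ lies in positions $\le r-1$. If it is also bounded, it lies in positions $[-1,r-1]$. By Corollary 5, condition (G) holds when $-K_X$ is ample, and when $-K_X$ is nef and $a\notin\mathbb Z$.

## 4. The splitting argument

**Proposition 7.** *Suppose that $-K_X$ is nef and that $E$ is represented by a minimal free complex $Q$ in positions $[-1,r-1]$. Then $E$ splits in each of the following cases:*

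* (a) *$n>2r$ and $-K_X$ is ample;*
* (b) *$n>3r$;*
* (c) *$n>2r$ and $2a\notin\mathbb Z$;*
* (d) *$r=2$ and $n\ge4$.*

*Proof.* Let $Q^b$ be the last nonzero term, so $0\le b\le r-1$. Fix homogeneous bases of the terms of $Q$.

**Step 1: the case $b=0$.** Suppose that $Q^{-1}$ has rank $p>0$. The differential is then a $(p+r)\times p$ matrix with entries in $\mathfrak m$, and it has rank $p$ at every point of $U$. Its ideal of maximal minors is thus $\mathfrak m$-primary, of height $n+1$. But a proper ideal of maximal minors of such a matrix has height at most $r+1$ [EN], and $r<n$. Hence $Q^{-1}=0$ and $E$ splits.

From now on we assume $b\ge1$ and derive a contradiction.

**Step 2: the last term of $\Lambda^kQ$.** Put $q=\operatorname{rank}Q^b$. The map $Q^{b-1}\to Q^b$ is surjective on $U$, so $Q^{b-1}\ne0$. For every $k\ge1$, the last nonzero term $T_k$ of $\Lambda^kQ$ and its position $\tau_k$ are as follows.

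| Case | $T_k$ | $\tau_k$ |
|---|---|---|
| $b$ odd | $S^kQ^b$ | $kb$ |
| $b$ even, $k\le q$ | $\Lambda^kQ^b$ | $kb$ |
| $b$ even, $k\ge q$ | $\Lambda^qQ^b\otimes S^{k-q}Q^{b-1}$ | $kb-(k-q)$ |

Put $\sigma_k=\tau_k+k$ and $\sigma_0=0$. The increments $\sigma_{k+1}-\sigma_k$ are nonincreasing and belong to $\{b,b+1\}$. In particular they lie between $1$ and $r$.

By (7), $H^{\tau_k}(\Lambda^kQ)$ injects into $H^{\tau_k}_*(\Lambda^kE)$ when $\sigma_k\le n$. Together with (F1) and Corollary 5, this gives:

> $(*)$ If $r<\sigma_k<n$, then $-K_X$ is not ample, and every basis monomial of $T_k$ has degree $ka-\iota$.

In case (d) we have $b=1$. Then $0\ne H^2(\Lambda^2Q)$ injects into $H^2_*(\det E)=0$, a contradiction.

In the other cases, let $k$ be the least integer with $\sigma_k>r$. Then $k\ge2$ and $\sigma_k\le2r<n$, so $(*)$ applies to $k$. This settles case (a).

**Step 3: $(*)$ also applies to $k+1$.** In case (b), we have $\sigma_{k+1}\le3r<n$.

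In case (c), $(*)$ gives $ka\in\mathbb Z$, so $k\ge3$. Since the increments are nonincreasing,
$$\sigma_{k+1}-\sigma_{k-1}\le\sigma_2\le\sigma_{k-1}\le r.$$
Hence $\sigma_{k+1}\le2r<n$.

It follows that if a basis monomial of $T_{k+1}$ is the product of a basis monomial of $T_k$ and a basis element $y$ of $Q$, then
$$\deg y=a.\tag{8}$$
Such a $y$ exists, so $a\in\mathbb Z$. This settles case (c).

**Step 4: the end of case (b).** Suppose first that $b$ is odd or that $k<q$. Then every basis element of $Q^b$ can serve as $y$ in (8). So $T_k$ is generated in degree $ka$. This contradicts $(*)$, because $\iota>0$.

Suppose now that $b$ is even and $k\ge q$. Then every basis element of $Q^{b-1}$ can serve as $y$, so $Q^{b-1}$ is generated in degree $a$.

The dual complex $Q^*$ is minimal, represents $E^*$, and lies in positions $[1-r,1]$. By (7) for the first exterior power, its cohomology injects into $H^0_*(E^*)\oplus H^1_*(E^*)$. By (4), this vanishes in degrees $<-a$. So by (F2), all basis elements of $Q^*$ have degree $\ge-a$. Equivalently, all basis elements of $Q$ have degree $\le a$.

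Minimality now forces the map $Q^{b-2}\to Q^{b-1}$ to be zero. Since $b\ge2$, the complex $Q|_U$ is exact in positions $b-1$ and $b$. So $Q^{b-1}\to Q^b$ is an isomorphism on $U$. Its determinant is then an element of $\mathfrak m$ with no zero on $U$, which is impossible because $\dim R>1$. ∎

Parts (a) and (c) of Theorem 1 already follow. For (b) and (d), we still need condition (G) when $a$ is an integer.

## 5. The remaining twist on projective space

In this section $M=\mathbb P^n$ and $R=\mathbb C[x_0,\dots,x_n]$. The next lemma shows that a sufficiently isolated cohomology class forces cohomology in the exterior square.

**Lemma 8.** *Let $C$ be a bounded minimal free complex with no cohomology in negative degrees. Let $i,p$ be integers with $0\le p\le n$ and $i+p$ odd. Suppose that*
$$H^i(C)_0\ne0,\qquad H^{i-m+1}(C)_m=0\quad\text{for }1\le m\le p.$$
*Then $H^{2i-p}(\Lambda^2C)_p\ne0$.*

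*Proof.* By (F2), $C$ is generated in degrees $\ge0$. Choose $0\ne\eta\in C^i_0$. It is a cycle and is nonzero modulo $\mathfrak m$. Since $C/\mathfrak mC$ has zero differential, there is a graded chain map $\varepsilon:C\to\mathbb C[-i]$ with $\varepsilon(\eta)=1$.

Let $K$ be the Koszul resolution of $\mathbb C=R/\mathfrak m$, so that $K^{-m}=\Lambda^m\mathbb C^{n+1}\otimes R(-m)$. Let $K'\subset K$ be the subcomplex formed by the terms with $m\le p$.

We construct a graded chain map $\alpha:K'[-i]\to C$ with $\alpha(1)=\eta$, by induction on $m$. For a basis element $e$ of $K^{-m}$, the element $\alpha(de)$ is a cycle of $C$ in position $i-m+1$ and degree $m$. By hypothesis it is a boundary, so we can choose $\alpha(e)$ with $d\alpha(e)=\alpha(de)$.

Since $C$ is bounded and free, $\varepsilon$ lifts to a chain map $\beta:C\to K[-i]$. Both $\beta\alpha$ and the inclusion $K'[-i]\subset K[-i]$ lift the augmentation, so they are homotopic.

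The complex $K\otimes K$ is the exterior algebra over $R$ on generators $e'_l,e''_l$ $(0\le l\le n)$, with $de'_l=de''_l=x_l$. Its cohomology is the exterior algebra over $\mathbb C$ on the cycles $u_l=e'_l-e''_l$. Put $u=u_1\cdots u_p$, with $u=1$ if $p=0$. This is a cycle of $K'\otimes K'$ in position $-p$ and degree $p$, and it is not a boundary in $K\otimes K$.

Interchanging the two factors multiplies $u$ by $(-1)^p$. Shifting both factors by $-i$ introduces a further sign $(-1)^i$. As $i+p$ is odd, $u$ is antisymmetric in $K'[-i]\otimes K'[-i]$.

Thus $(\alpha\otimes\alpha)(u)$ is a cycle of $\Lambda^2C$ in position $2i-p$ and degree $p$. It is not a boundary, since $\beta\otimes\beta$ sends its class to the nonzero class of $u$. ∎

**Proposition 9.** *Let $E$ be a nef bundle of rank $r\ge2$ on $\mathbb P^n$ with $c_1(E)=n+1$, and let $n>2r$. Then $H^j_*(E)=0$ if*
$$2r-1\le j\le n-2\qquad\text{or}\qquad r\le j\le n-r-3.$$
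*In particular, (G) holds if $n>3r$, or if $r=2$ and $n\ge5$.*

*Proof.* Here $a=0$ and $-K_X$ is nef. In both ranges, Corollary 5 reduces the claim to $H^j(E(-n-1))=0$.

**First range.** Put $i=n-j$, so that $2\le i\le n-2r+1$. By Serre duality we must show that $H^i(E^*)=0$. Suppose not, and take $C=C(E^*,n-r)$.

This complex lies in positions $\ge1-r$, and by (4) it has no cohomology in negative degrees. By (3), $H^{i-m+1}(E^*(m))=0$ for $1\le m\le i-1$. So Lemma 8 with $p=i-1$ gives
$$H^{i+1}(\Lambda^2C)_{i-1}\ne0.$$
Since $i+1\le n-2(r-1)$, the injection (7) yields $H^{i+1}(\Lambda^2E^*(i-1))\ne0$.

If $r\ge3$, this contradicts (3). If $r=2$, it is impossible because $\Lambda^2E^*$ is a line bundle and $0<i+1<n$.

**Second range.** Put $G=E(-n-1)$ and suppose that $H^j(G)\ne0$. Take $C=C(G,n-2)$. This complex lies in positions $\ge-1$, and by (2) it has no cohomology in negative degrees.

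Choose $p\in\{j-r,\,j-r+1\}$ with $j+p$ odd. For $1\le m\le p$ we have $j-m+1\ge r$, so $H^{j-m+1}(G(m))=0$ by (1). Lemma 8 gives $H^h(\Lambda^2C)_p\ne0$, where
$$h=2j-p\in\{j+r-1,\ j+r\}.$$
We have $r<h+2<n$. So (7) gives
$$H^h\big(\Lambda^2E(p-2n-2)\big)\ne0,$$
and Corollary 5 forces $p-2n-2=-n-1$. This is impossible, because $p\le n$.

If $n\ge3r+1$, the two ranges together cover $r\le j\le n-2$.

If $r=2$ and $n\ge5$, the first range is $3\le j\le n-2$. Since $E^*$ is a twist of $E$, Serre duality and $H^{n-2}_*(E)=0$ give $H^2_*(E)=0$ as well. ∎

### Proof of Theorem 1

If $-K_X$ is ample or $a\notin\mathbb Z$, then (G) holds by Corollary 5. This includes cases (a) and (c).

Otherwise $a\in\mathbb Z$, and we twist $E$ so that $a=0$. Then $E$ is nef with $c_1(E)=n+1$. Proposition 9 gives (G) in case (b), and in case (d) when $n\ge5$.

Whenever (G) holds, $C(E,n-2)$ lies in positions $[-1,r-1]$, and Proposition 7 shows that $E$ splits.

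The only case left is $r=2$, $n=4$, with $E$ nef and $c_1=5$. Here
$$\xi^5=c_1^4-3c_1^2c_2+c_2^2=c_2^2-75c_2+625.$$
This is nonzero, since the discriminant $3125$ is not a square. Hence the nef divisor $-K_X=2\xi$ is big. Rank two weak Fano bundles on $\mathbb P^4$ split by [Y, Proposition 2.2]. ∎

### Proof of Corollary 3

We may assume $r\ge2$. If $E$ is nef, then $-K_X=r\xi+(n+1-c_1)H$ is ample for $c_1\le n$ and nef for $c_1=n+1$. The first assertion follows from Theorem 1(a) and (b).

For the second, adjunction gives $\omega_Z=\mathcal O_Z(c_1-n-1)$. So $c_1\le n$ if $Z$ is Fano, and $c_1=n+1$ if $\omega_Z$ is trivial. The bundle therefore splits, and $Z$ is cut out by $r$ forms. ∎

## 6. Complete intersections

Write $R=S/(f_1,\dots,f_c)$, where $S$ is a polynomial ring and $f_1,\dots,f_c$ is a homogeneous regular sequence. Free resolutions over $R$ may be infinite. The following statement, which needs no positivity hypothesis, shows that ours is finite.

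**Proposition 10.** *If $E$ satisfies (G) and $n\ge3r$, then $Q=C(E,n-2)$ is bounded.*

*Proof.* We know that $Q$ lies in positions $\le r-1$, that $H^j(Q)=0$ for $j<0$, and that $H^j_{\mathfrak m}(Q)=0$ for $j<n$.

Lift the differential of $Q$ to maps $\tilde d$ of free $S$-modules, and write $\tilde d^{\,2}=\sum_l f_l\tilde t_l$. The reductions $t_l:Q\to Q[2]$ are chain maps, the Eisenbud operators [E, §1]. We ignore their internal degrees.

The complex $\cdots\to Q^{-1}\to Q^0$ is the minimal free resolution of a finitely generated module $B$. By the finiteness theorem of Gulliksen and Eisenbud (see [A, §9.1]), the $t_l$ induce commuting operators on
$$\operatorname{Ext}^*_R(B,\mathbb C)=\bigoplus_{j\ge0}\operatorname{Hom}_R(Q^{-j},\mathbb C),$$
and make it a finitely generated $\mathbb C[t_1,\dots,t_c]$-module.

It suffices to show that each $t_l^{\,r}$ is null-homotopic on $Q$. By minimality it then acts as zero on this module. The module is then finite-dimensional, so $Q$ is bounded.

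**Nilpotence on $U$.** Let $\mathcal E$ be the pullback of $E$ to $U$. Since $Q|_U\simeq\mathcal E$, the operator $t_l$ restricts to a class
$$\theta\in\operatorname{Ext}^2_U(\mathcal E,\mathcal E)=H^2(U,\mathcal End\,\mathcal E).$$
For $1\le m\le r$ we have $0<2m<n$, so
$$\operatorname{tr}(\theta^m)\in H^{2m}(U,\mathcal O_U)=H^{2m}_*(\mathcal O_M)=0.$$

Express the coefficients in the Cayley–Hamilton identity through traces of powers, and polarize. For $r\times r$ matrices $A_1,\dots,A_r$, this writes
$$\sum_{\pi\in\mathfrak S_r}A_{\pi(1)}\cdots A_{\pi(r)}$$
as a rational linear combination of multilinear terms $\operatorname{tr}(W_1)\cdots\operatorname{tr}(W_s)\,W_0$. Here $s\ge1$, the $W_i$ are words in $A_1,\dots,A_r$, and $W_1,\dots,W_s$ are nonempty.

This is an identity of sheaf maps $(\mathcal End\,\mathcal E)^{\otimes r}\to\mathcal End\,\mathcal E$. Apply it to the cup power
$$\theta^{\otimes r}\in H^{2r}\big(U,(\mathcal End\,\mathcal E)^{\otimes r}\big).$$
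This class is invariant under permutations of the factors, because $\theta$ is an even class. One side of the identity gives $r!\,\theta^r$. Every term on the other side has a factor $\operatorname{tr}(\theta^m)=0$. Hence $\theta^r=0$.

**Nilpotence over $R$.** By adjunction,
$$\operatorname{Hom}_{D(R)}\big(Q,R\Gamma(U,Q)[2r]\big)=\operatorname{Ext}^{2r}_U(\mathcal E,\mathcal E).$$
Since $\theta^r=0$, the triangle (6) shows that $t_l^{\,r}:Q\to Q[2r]$ factors in $D(R)$ through $R\Gamma_{\mathfrak m}(Q)[2r]$.

That complex has cohomology only in positions $\ge n-2r\ge r$, while $Q$ lies in positions $\le r-1$. Every morphism from $Q$ to it is therefore zero. So $t_l^{\,r}=0$ in $D(R)$. As $Q$ is a bounded above complex of free modules, $t_l^{\,r}$ is null-homotopic. ∎

### Proof of Theorem 2

In case (a), $-K_X$ is ample. In case (b), it is nef and $a\notin\mathbb Z$. In both cases Corollary 5 gives (G). By Proposition 10 and Lemma 6, $E$ is represented by a minimal free complex in positions $[-1,r-1]$. Now apply Proposition 7(a) in case (a), and Proposition 7(b) in case (b). ∎

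## References

[A] L. Avramov, *Infinite free resolutions*, in: Six Lectures on Commutative Algebra, Progr. Math. 166, Birkhäuser, 1998.

[ACM] C. Anghel, I. Coandă, N. Manolache, *Globally generated vector bundles on $\mathbb P^n$ with $c_1=4$*, arXiv:1305.3464; *Globally generated vector bundles with $c_1=5$ on $\mathbb P^n$, $n\ge4$*, arXiv:2002.07167.

[APW] V. Ancona, T. Peternell, J. Wiśniewski, *Fano bundles and splitting theorems on projective spaces and quadrics*, Pacific J. Math. 163 (1994).

[E] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[EN] J. Eagon, D. Northcott, *Ideals defined by matrices and a certain complex associated with them*, Proc. Roy. Soc. London A 269 (1962).

[FG] O. Fujino, Y. Gongyo, *On images of weak Fano manifolds*, Math. Z. 270 (2012).

[FHI] T. Fukuoka, W. Hara, D. Ishikawa, *Rank two weak Fano bundles on Fano threefolds of Picard rank one*, arXiv:2505.03263.

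[H] G. Horrocks, *Vector bundles on the punctured spectrum of a local ring*, Proc. London Math. Soc. 14 (1964).

[KPR] N. Mohan Kumar, C. Peterson, A. P. Rao, *Monads on projective spaces*, Manuscripta Math. 112 (2003).

[L] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.

[MOS] R. Muñoz, G. Occhetta, L. Solá Conde, *A classification theorem on Fano bundles*, arXiv:1204.4793.

[O] M. Ohno, *Nef vector bundles on a projective space with first Chern class three*, arXiv:1604.05847; see also arXiv:1703.03571.

[PSW] T. Peternell, M. Szurek, J. Wiśniewski, *Numerically effective vector bundles with small Chern classes*, in: Complex Algebraic Varieties (Bayreuth, 1990), Lecture Notes in Math. 1507, Springer, 1992.

[T1] Y. Takahashi, *Weak Fano bundles of rank 2 over hyperquadrics $Q^n$ of dimension $n\ge5$*, arXiv:2501.11047.

[T2] Y. Takahashi, *Rank-two weak Fano bundles on a four-dimensional quadric hypersurface $Q^4$*, arXiv:2608.13916.

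[Y] K. Yasutake, *On the classification of rank 2 almost Fano bundles on projective space*, arXiv:1004.2544.
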